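\documentclass{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{definition}{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Ot}{\tilde{O}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\norm}[1]{\|#1\|}
\DeclareMathOperator{\nnz}{nnz}
\DeclareMathOperator{\den}{den}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\round}{round}

\title{Solving Sparse Linear Systems Exactly Faster than Matrix Multiplication,\\ and Bit Complexity without Condition Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
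We show that a nonsingular $n\times n$ integer linear system with $\Ot(n)$ nonzero entries of logarithmic length can be solved exactly in $\Ot(n^{\omega-(\omega-2)^3/(\omega-1)^2})$ bit operations. This is below matrix multiplication time for every $\omega>2$, and the exponent is $2.24$ for $\omega=9/4$. The same bound holds for the determinant. Previous solvers for general sparse systems beat $n^\omega$ only for approximate solutions, under a bound on the condition number.

The algorithm runs block Gaussian elimination on a compressed representation of rational matrices. The same representation answers two questions of Ghadiri, Peng and Vempala. First, the exact inverse of an integer matrix can be maintained under rank-one updates in nearly quadratic bit complexity per update and per solve. Second, weighted linear regression can be solved to high accuracy in matrix multiplication time, even when the matrix is exponentially ill-conditioned and the weights have $n$ bits. As a consequence, the condition number can be removed from their bound for linear programming, and the output can be made exactly feasible.
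\end{abstract}

\tableofcontents

\section{Introduction}

Linear systems account for most of the running time of high-accuracy algorithms in continuous optimization. When bit operations are counted, the solvers for $Ax=b$ fall into two families. Numerical solvers pay a factor of at least $\log(\kappa/\epsilon)$, where $\kappa$ is the condition number and $\epsilon$ is the error. Exact solvers return the rational solution, in time that depends only on the size of the input. The factor $\log(\kappa/\epsilon)$ can be large. The bidiagonal matrix with entries $1$ and $2$ has $\log\kappa=\Omega(n)$, and recovering an exact solution requires $\log(1/\epsilon)=\Omega(n)$ in general.

For one dense system with $\ell$-bit integer entries, Storjohann \cite{Sto05} showed that the exact solution costs only $\Ot(n^\omega\ell)$ bit operations. The known ways of exploiting sparsity to beat this bound are numerical. Peng and Vempala \cite{PV21} solved sparse, polynomially conditioned systems approximately in less than $n^\omega$ time, and Nie \cite{Nie22} improved their exponent. Recently, Kelner \cite{Kel26} obtained $\Ot(n\cdot\nnz(A)\log(\kappa/\epsilon))$ for short entries. For ill-conditioned systems or exact solutions, all these bounds are at least cubic. The best exact bound that uses sparsity is $\Ot(n^{2.5})$ for $\nnz(A)=\Ot(n)$, due to Eberly, Giesbrecht, Giorgi, Storjohann and Villard \cite{EGG06,EGG07}. Sparse matrices can be inverted in less than $n^\omega$ time over a finite field \cite{EGG07}, and Giesbrecht \cite{Gie26} has gone below $n^\omega$ for Smith forms modulo $p^2$. Over the rationals, to our knowledge, the fastest method for a general sparse system has been to treat it as dense.

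The same division appears in optimization. Ghadiri, Peng and Vempala \cite{GPV23} proved that inverse maintenance is stable with $\Ot(\log(\kappa/\epsilon))$ bits, and derived bit complexity bounds for regression and linear programming (LP). They also gave an LP algorithm based on exact solves, which avoids $\log\kappa$ but loses a factor of $\sqrt n$. They asked whether exact solvers admit inverse maintenance, and whether the weighted systems $A^\top WAx=g$ of interior point methods can be solved in matrix multiplication time when the weights are long.

In this paper we remove the condition number in all three settings: sparse systems, changing systems, and weighted systems.

\subsection{Results}

All running times count bit operations. All algorithms are randomized and succeed with high probability. Our main result is the following.

\begin{theorem}[Exact sparse linear systems]\label{thm:sparse}
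Let $A\in\Z^{n\times n}$ be nonsingular and $b\in\Z^n$, with $\ell$-bit entries. Let $\theta=\frac{\omega-2}{\omega-1}$. Then $A^{-1}b\in\Q^n$ and $\det A$ can be computed exactly in time
\[
\Ot\bigl(n^{2+\theta}\cdot\nnz(A)^{\theta^2}\cdot\ell\bigr).
\]
\end{theorem}

The bound equals $n^\omega\ell$ when $\nnz(A)=n^{\omega-1}$. It is polynomially smaller whenever $\nnz(A)\le n^{\omega-1-\Omega(1)}$, which is the range of sparsity in which \cite{PV21} beats matrix multiplication for polynomially conditioned systems. For $\nnz(A)=\Ot(n)$ the exponent is
\[
2+\theta+\theta^2=\omega-\frac{(\omega-2)^3}{(\omega-1)^2}.
\]
With the recent bound $\omega\le 9/4$ \cite{OAI26}, this is $2.24$. The solution can be verified within the same time, so that part of the algorithm can be made Las Vegas.

Our second result is an inverse maintenance data structure that makes no numerical error.

\begin{theorem}[Exact inverse maintenance]\label{thm:dynamic}
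There is a data structure that supports any polynomially long, adaptively chosen sequence of the following operations. We assume that $A\in\Z^{n\times n}$ stays nonsingular and that $A,u,v,b$ always have $\ell$-bit integer entries.
\begin{itemize}
\item \textsc{Initialize}$(A)$, in time $\Ot(n^\omega\ell)$.
\item \textsc{Update}$(u,v)$: sets $A\leftarrow A+uv^\top$ and returns $\det A$, in amortized time $\Ot(n^2\ell)$.
\item \textsc{Query}$(b)$: returns $A^{-1}b$ and $A^{-\top}b$ exactly, in time $\Ot(n^2\ell)$.
\end{itemize}
\end{theorem}

The query time is nearly optimal, because the answer can have $\Omega(n^2\ell)$ bits. Fraction-free updates \cite{Edm67,Bar68,Esc22} perform $O(n^2)$ operations on numbers of $\Ot(n\ell)$ bits, and solving from scratch costs $\Ot(n^\omega\ell)$. The bounds for approximate inverse maintenance \cite{GPV23,ABGZ24} depend on $\log\kappa$. Theorem~\ref{thm:dynamic} shows, for example, that the basis update and the two solves of an exact simplex pivot have nearly quadratic amortized bit complexity.

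Our third result achieves the running time asked for in \cite[Section~6]{GPV23}, for high-accuracy solutions. We write $\pi_B$ for the orthogonal projection onto the column space of $B$.

\begin{theorem}[Weighted linear regression]\label{thm:weighted}
Let $A\in\Z^{n\times d}$ have full column rank and $\ell$-bit entries. Let $W$ be diagonal with positive $\ell_W$-bit integer entries, let $g\in\Z^d$ have $\ell_g$-bit entries, and let $x=(A^\top WA)^{-1}g$. For $0<\epsilon<1/2$, we can compute $\hat x$ and an explicit matrix $\tilde P$ with
\[
\norm{\hat x-x}_{A^\top WA}\le\epsilon\norm{x}_{A^\top WA},\qquad \norm{\tilde P-\pi_{W^{1/2}A}}\le\epsilon,
\]
in time $\Ot\bigl(n^\omega(\ell+\log(1/\epsilon)+\ell_W/n+\ell_g/n)\bigr)$.
\end{theorem}

The exact solution cannot be written down in this time when $\omega<3$ and $\ell_W$ is large. For example, if $A^\top WA=\diag(w)+\one\one^\top$ with distinct $\ell_W$-bit primes $w_i$, and $g=\one$, then every coordinate of $x$ has $\Omega(d\ell_W)$ bits.

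Finally, consider the LP $\min\{c^\top x: A^\top x=b,\ x\ge0\}$. It has inner radius $r$ if some feasible point satisfies $x\ge r\one$, and outer radius $R$ if all feasible points have norm at most $R$. Let $\alpha$ be the dual exponent of matrix multiplication.

\begin{corollary}[Linear programming]\label{cor:lp}
Suppose $A\in\Z^{n\times d}$ has full column rank, $A,b,c$ have $\ell$-bit integer entries, and $r,R>0$ and $0<\epsilon<1/2$ are given. Let $\Lambda=\log\frac{nR}{r\epsilon}$. An exactly feasible point with objective value within $\epsilon\norm cR$ of the optimum can be computed in time
\[
\Ot\bigl(n^\omega\ell+(n^\omega+n^{2.5-\alpha/2}+n^{2+1/6})\Lambda^2\bigr).
\]
\end{corollary}

The proof is a reduction to one well-conditioned instance, so any faster numerical LP solver improves the second term.

\subsection{Techniques}

Dixon's lifting \cite{Dix82} finds the $\Ot(n)$ base-$p$ digits of $A^{-1}b$ one after another, each by a solve modulo $p$. Block Krylov methods make such solves cheap for sparse matrices, but only when many right-hand sides are available at once. The task is therefore to remove the sequential dependence among the digits. High-order lifting \cite{Sto05} does this with dense $n\times n$ products, which we cannot afford.

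We use recursive block elimination \cite{Str69} instead. For short inputs, an $m\times m$ Schur complement has entries of $H=\Ot(n)$ bits, and so takes $m^2H$ bits to write. However, its \emph{height} is only $O(H)$. This implies that for every $r$, subtracting a matrix of rank $r$ leaves norm $2^{O(H/r)}$, and subtracting another one leaves a common denominator of $O(H/r)$ bits. We store these low-rank matrices for $r=1,2,4,\dots,\rho$, each to $O(H/r)$ bits, and call the result a \emph{skeleton}. It has $\Ot(mH)$ bits.

When $\rho=m$, the skeleton determines the matrix. We show that such matrices can be added, multiplied and inverted in time $\Ot(m^{\omega-1}H)$ without being expanded. When $\rho<m$, the skeleton determines the matrix up to one unknown integer matrix with $O(H/\rho)$-bit entries. To apply that matrix to a long vector, we cut the vector into about $\rho$ short pieces and work modulo a small power of $p$. The pieces are independent, so they form the batch that block Krylov methods need. The algorithm uses these partial skeletons at the top of the recursion and complete ones below.

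Several ingredients come from earlier work. The denominator half of a skeleton is a version of the outer product adjoint formula of Storjohann \cite{Sto15}, which Birmpilis, Labahn and Storjohann \cite{BLS23} compute for the inverse of an integer matrix in matrix multiplication time. Trading the number of vectors against their length is standard in that literature \cite{EGV00,Sto05,BLS23}. The other half is found by randomized range finding \cite{HMT11}. What we add is an arithmetic that is closed on skeletons, and the use of partial skeletons together with modular solves. Theorem~\ref{thm:dynamic} also uses the logarithmic method \cite{BS80}. Theorem~\ref{thm:weighted} starts from the greedy basis used by Vavasis \cite{Vav94}; a similar independence from weights is known for polynomial matrices \cite{Nei16}.

\subsection{Discussion}

The gain in Theorem~\ref{thm:sparse} is small, and we do not reach the output size $n^2\ell$. The theorem shows that sparsity alone, with no assumption on conditioning or accuracy, suffices to beat matrix multiplication. When $\log(\kappa/\epsilon)$ is small, Kelner's algorithm is both faster and simpler. Corollary~\ref{cor:lp} keeps the dependence on $R/r$, and we make no claim about the worst-case cost of exact LP.

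\paragraph{Outline.} Section~\ref{sec:arith} develops the compressed arithmetic. Section~\ref{sec:systems} proves Theorem~\ref{thm:sparse}, and Section~\ref{sec:dynamic} proves Theorem~\ref{thm:dynamic}. Section~\ref{sec:weighted} treats weighted regression and LP.

\subsection{Notation and Preliminaries}

Logarithms are in base two, and $\norm\cdot$ is the Euclidean or spectral norm. We write $\norm x_M^2=x^\top Mx$. Singular values are $\sigma_1\ge\sigma_2\ge\cdots$. The notation $S\equiv T\pmod 1$ means that $S-T$ is an integer matrix. The notation $\Ot$ hides polylogarithmic factors in the dimensions and bit lengths. We take dimensions to be powers of two, padding with zeros, or with an identity block for matrices that will be inverted.

We let $\omega\in(2,3]$ be any number for which $n\times n$ matrices with $k$-bit integer entries can be multiplied in time $\Ot(n^\omega k)$. Every number above the algebraic exponent in characteristic zero qualifies. Numerical exponents are quoted without this arbitrarily small excess.

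Integer arithmetic, gcds and continued fractions take nearly linear time \cite{GG13}. In particular, a fraction with denominator at most $2^k$ can be recovered in nearly linear time from an approximation with error below $2^{-2k-1}$. We also use the following results.

\begin{fact}[\cite{DDH07}]\label{fact:inv}
If $M$ is a $t\times t$ positive definite matrix with $O(k)$-bit fixed-point entries and $\norm M,\norm{M^{-1}}\le2^k$, then $M^{-1}$ can be computed to error $2^{-k}$ in time $\Ot(t^\omega k)$.
\end{fact}

\begin{fact}[{\cite{HM91}, \cite[Chapter~3]{Sto00}}]\label{fact:tri}
Given an integer $e\ge2$ and a $t\times t$ matrix $Y$ over $\Z/e$, an invertible $Q$ with $QY$ upper triangular can be computed in time $\Ot(t^\omega\log e)$. The factorization of $e$ is not needed.
\end{fact}

Triangularizing $Q$ and inverting the triangular factor gives $Q^{-1}$ in the same time.

\begin{fact}[{\cite[Theorem~5.39]{Ver12}}]\label{fact:sign}
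There is a constant $C$ with the following property. If $V$ has $r$ orthonormal columns and $\Omega$ has $t\ge C(r+u)$ columns of independent random signs, then $\sigma_r(V^\top\Omega)\ge1$ with probability at least $1-2^{-u}$.
\end{fact}

\begin{fact}[{\cite[Section~4]{EGG07}}]\label{fact:krylov}
Let $p>n^4$ be prime, and let $M\in\mathbb F_p^{n\times n}$ be nonsingular. Suppose $M$ and $M^\top$ can be applied to a vector in $O(\mu)$ field operations, with $\mu\ge n$. For $t\le n$ and $B\in\mathbb F_p^{n\times t}$, a Las Vegas algorithm computes $M^{-1}B$ in $\Ot(n\mu+nt^{\omega-1})$ field operations.
\end{fact}

Fact~\ref{fact:krylov} is the algorithm of \cite{EGG07} with blocking factor $t$, run on a single block of $t$ columns. It factors the preconditioned inverse into two block Krylov matrices and the inverse of a block Hankel matrix. Forming the Hankel matrix and applying the Krylov matrices takes $O(n)$ matrix-vector products. Computing and applying the structured Hankel inverse takes $\Ot((n/t)t^\omega)$ operations.

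\section{Exact Arithmetic with Compressed Matrices}\label{sec:arith}

\subsection{The Height of a Matrix}

For a rational matrix $T$, let $\den(T)$ be the least common denominator of its entries. The Smith form of $\den(T)T$ gives
\[
T=P\diag(a_i/e_i)\,Q,
\]
where $P,Q$ are unimodular, the fractions are in lowest terms, $a_i\mid a_{i+1}$ and $e_{i+1}\mid e_i$. We write $e_i(T)$ for these denominators. For $i>\rank T$ we set $e_i=1$ and $\sigma_i=0$. The columns of $T$ modulo $1$ generate a finite group $\cG(T)\cong\bigoplus_i\Z/e_i$.

\begin{definition}[Height]
Let $h_\infty(T)=\sum_i\log(1+\sigma_i(T))$ and $h_f(T)=\sum_i\log e_i(T)$. The height of $T$ is $h(T)=h_\infty(T)+h_f(T)$.
\end{definition}

Up to an additive $O(n)$, this is the classical logarithmic height of the subspace $\{(x,Tx)\}$. An $n\times n$ integer matrix with $\ell$-bit entries has height $O(n(\ell+\log n))$. By monotonicity,
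\begin{equation}\label{eq:decay}
\sigma_r(T)\le2^{h_\infty(T)/r},\qquad e_r(T)\le2^{h_f(T)/r}.
\end{equation}

\begin{lemma}\label{lem:height}
The following hold for rational matrices.
\begin{enumerate}
\item If $\Pi$ is integral and $R\equiv\Pi T\pmod1$, then $e_i(R)\le e_i(T)$ for all $i$.
\item Neither $h_\infty$ nor $h_f$ increases on passing to a submatrix or to the transpose.
\item The sum and the product of $T_1,\dots,T_j$ have height at most $j\sum_a h(T_a)$.
\item If $T$ is invertible, then $h(T^{-1})=h(T)$.
\end{enumerate}
\end{lemma}
\begin{proof}
We have
\[
1+\sigma_i(T)=\min_L\,(1+\norm{T-L}),\qquad e_i(T)=\min_L\,\den(T-L),
\]
where $L$ ranges over real, respectively rational, matrices of rank less than $i$. The first formula is standard. For the second, truncating the Smith form attains $e_i$. Conversely, if $e(T-L)$ is integral, then $e\cG(T)=\cG(eL)$ is generated by fewer than $i$ elements, which forces $e_i\mid e$.

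Parts 1 and 2 follow. For part 3, let $\phi$ be either $1+\norm\cdot$ or $\den$. Both $\phi(S+T)$ and $\phi(ST)$ are at most $\phi(S)\phi(T)$. Subtracting a matrix of rank less than $i$ from each $T_a$ changes the sum or product by rank at most $j(i-1)$. Hence each of its $j$ minima with indices $j(i-1)+1,\dots,ji$ is at most the product of the $i$th minima of the $T_a$. Take logarithms and sum over $i$.

For part 4, inversion replaces $\sigma_i$ by $1/\sigma_i$, so it lowers $h_\infty$ by $\log|\det T|$. It replaces the denominators $e_i$ by $|a_i|$, so it raises $h_f$ by the same amount.
\end{proof}

\subsection{Graded Sums and Window Queries}

For the rest of this section, fix powers of two $\rho\le n\le H$, and put
\[
\beta=H/\rho,\qquad \cU=n\rho^{\omega-2}H=n\rho^{\omega-1}\beta.
\]
We assume $\beta\ge\log H\ge2$, so that any polynomial in $H$ is $2^{O(\beta)}$. Here $\Ot$ hides powers of $\log H$, and failure probabilities are $H^{-c}$ for any desired constant $c$.

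\begin{definition}[Graded sum]
An integer matrix with $n$ rows is \emph{thin}, of width $r$ and length $k\ge\beta$, if it has $r$ columns, its entries are at most $2^k$ in absolute value, and $rk=\Ot(H)$. A \emph{term} of width $r$ and length $k$ is an expression $UV^\top/z$, where $U,V$ are such matrices and $1\le z\le2^k$ is an integer. A \emph{graded sum} is a sum of $\Ot(1)$ terms, kept in factored form.
\end{definition}

The hidden factors in this definition will not accumulate. Lemma~\ref{lem:compress} outputs graded sums of a fixed size, and we apply it again after every bounded number of operations. Lengths are upper bounds, so we may multiply them by constants. A term has height $O(rk)$, and hence a graded sum has height $\Ot(H)$.

\begin{lemma}[Thin products]\label{lem:thin}
Let $U$ be thin of width $r$ and length $k$, and let $r'k'=\Ot(H)$ with $k'\ge\beta$. Each of the following can be computed in time $\Ot(\cU)$.
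\begin{enumerate}
\item $U^\top B$, for $B$ thin of width $r'$ and length $k'$.
\item $UC$, for an $r\times r'$ matrix $C$ with $O(k')$-bit entries, provided $k=O(k')$.
\item A graded sum equal to the product of two given graded sums.
\end{enumerate}
\end{lemma}
\begin{proof}
For part 1, cut the columns of both matrices into $\beta$-bit digits. This gives two $n\times\Ot(\rho)$ matrices. We multiply them in time $\Ot(n\rho^{\omega-1}\beta)$ and add the shifted results.

For part 2, cut the columns of $C$ into $k$-bit digits. Both dimensions of the resulting matrix are $\Ot(H/k)$, so the product costs $\Ot(n(H/k)^{\omega-1}k)=\Ot(\cU)$.

For part 3, consider terms $UV^\top/z$ and $U'V'^\top/z'$ of lengths $k\le k'$. Their product is the term $(U(V^\top U'))V'^\top/(zz')$. It has the width of the second term and length $O(k')$, and parts 1 and 2 compute it. The case $k>k'$ is symmetric.
\end{proof}

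The exact product of a rational matrix with a thin matrix may be too long to write. We ask only for its digits near the radix point.

\begin{definition}[Window query]
A \emph{window query} to $T\in\Q^{n\times n}$ consists of a thin matrix $B$ of length $k$ and an integer $1\le q\le2^k$. The answer is a matrix $Y$ of $O(k)$-bit fixed-point numbers such that every entry of $Y-TB$ is within $2^{-k}$ of a multiple of $q$. We always allow the same queries to $T^\top$.
\end{definition}

A query to a sum, a submatrix or a block matrix reduces to queries to the matrices it is formed from. By increasing $k$ by a constant factor, one query gives each of the following.
\begin{itemize}
\item[(W1)] If $\norm T\le2^{O(k)}$, we get $TB$ to error $2^{-ck}$, for any constant $c$. Take $q$ much larger than the entries of $TB$.
\item[(W2)] If $eT$ is integral for a known $e\le2^{O(k)}$, we get $eTB\bmod q$ exactly. Query $eB$ and round.
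\item[(W3)] If $h(T)\le H$ and $b$ is a vector of $O(H)$-bit integers, we get $Tb$ exactly. Use (W1) with $k=\Theta(H)$, followed by continued fractions.
\end{itemize}

\begin{lemma}[Splitting]\label{lem:split}
Every graded sum can be written as $G=N+F$, with $N$ integral and $\norm F\le2^{O(\beta)}$, so that the following holds. For any thin $B$ of length $k$ and any $q\le2^k$, we can compute $NB\bmod q$ exactly, and $FB$ to error $2^{-k}$, in time $\Ot(\cU)$. In particular, a window query to $G$ takes time $\Ot(\cU)$.
\end{lemma}
\begin{proof}
It suffices to treat one term $UV^\top/z$, of width $r'$ and length $k'$. Write $U=\sum_{i=0}^a2^{i\beta}U_i$, where $a=\lceil k'/\beta\rceil$ and the $U_i$ have signed $\beta$-bit entries. Note that $ar'=\Ot(\rho)$. Write
\[
2^{i\beta}V^\top/z=Q_i+F_i,
\]
with $Q_i$ integral and the entries of $F_i$ in $[0,1)$. Define $N=\sum_iU_iQ_i$ and $F=\sum_iU_iF_i$. These add up to the term, and $\norm F\le2^{O(\beta)}$.

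We do not form all the $Q_i$ and $F_i$. The matrix
\[
D_i=Q_i-2^\beta Q_{i-1}=2^\beta F_{i-1}-F_i
\]
holds the $i$th base-$2^\beta$ digits after the radix point of $V^\top/z$. One long division per entry of $V$ yields the three thin matrices $Q_0^\top$, $zF_a^\top$ and $[D_1^\top\cdots D_a^\top]$. By Lemma~\ref{lem:thin}(1) we obtain $Q_0B$, $zF_aB$ and all $D_iB$ exactly. Now run the recurrences
\[
Q_iB=2^\beta Q_{i-1}B+D_iB,\qquad F_{i-1}B=2^{-\beta}(D_iB+F_iB).
\]
We run the first upward, modulo $q$. We run the second downward with $ck$ fractional bits. Its errors contract, so they stay below $2^{1-ck}$. If $B$ has width $r$, the recurrences and their starting values cost $\Ot(ar'rk+r'rk')=\Ot(\rho H)$.

Finally, multiply the thin matrix $[U_0\cdots U_a]$, of length $\beta$, by each stack of results, using Lemma~\ref{lem:thin}(2). This increases the errors by a factor $2^{O(\beta)}$, so a large constant $c$ suffices.
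\end{proof}

\subsection{Skeletons}

\begin{definition}[Skeleton]
A \emph{skeleton} of $T\in\Q^{n\times n}$ is a triple $(G_\infty,G_f,e)$ of two graded sums and a positive integer, such that $e(T-G_f)$ is integral. It is \emph{coarse} if $e\le2^{O(\beta)}$ and $\norm{T-G_\infty}\le2^{O(\beta)}$. It is \emph{fine} if $e=1$ and $\norm{T-G_\infty}\le2^{-3\beta}$.
\end{definition}

A graded sum $G$ has the fine skeleton $(G,G,1)$. A coarse skeleton does not determine $T$, and we supply the missing information modulo a prime $p\nmid\den(T)$. A \emph{modular query} asks for $TB\bmod q$ or $T^\top B\bmod q$, where $B$ is thin of length $\beta$ and $q\le2^{O(\beta)}$ is a power of $p$. Such a query has $\Ot(\rho)$ columns and asks for only $O(\beta)$ digits of each.

\begin{lemma}[From skeletons to windows]\label{lem:window}
Given a fine skeleton of $T$, a window query to $T$ takes time $\Ot(\cU)$. Given a coarse skeleton in which $p$ divides no denominator of $G_f$, it takes time $\Ot(\cU)$ and one modular query.
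\end{lemma}
\begin{proof}
Split $e(G_\infty-G_f)=N+F$ by Lemma~\ref{lem:split}, and define
\[
K=e(T-G_f)-N=F+e(T-G_\infty).
\]
The first expression shows that $K$ is integral. The second shows that $\norm K\le2^{O(\beta)}$, and that
\[
TB=G_\infty B+(KB-FB)/e.
\]
By Lemma~\ref{lem:split}, it therefore suffices to compute $KB$ exactly. After cutting $B$ into $\beta$-bit digits, we may assume that it has length $\beta$ and $\Ot(\rho)$ columns.

If the skeleton is fine, the entries of $KB-FB$ are at most $2^{-3\beta}\sqrt n\,2^\beta<1/4$. We approximate $FB$ and round.

If it is coarse, choose a power $q=2^{O(\beta)}$ of $p$ that exceeds twice the bound on the entries of $KB$. (The prime we use has $O(\log H)$ bits.) Then $KB$ is determined by
\[
KB\equiv eTB-eG_fB-NB\pmod q.
\]
The first product is a modular query. For the second, reduce the factors of each term modulo $q$, apply Lemma~\ref{lem:thin}, and invert the denominator modulo $q$. The third is given by Lemma~\ref{lem:split}.

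Queries to $T^\top$ use the transposed skeleton.
\end{proof}

\begin{lemma}[Multiplication]\label{lem:mult}
Given fine skeletons of $S$ and $T$, we can compute a fine skeleton of $ST$ with $\Ot(1)$ window queries to $S,T$ and $\Ot(\cU)$ further time. The same holds for coarse skeletons. If $p$ divides neither $e$ nor a denominator of $G_f$ in either input, the same is true of the output.
\end{lemma}
\begin{proof}
Let the skeletons be $(G_\infty,G_f,e)$ and $(G'_\infty,G'_f,e')$. For $v\in\{\infty,f\}$, put $R_v=S-G_v$ and $R'_v=T-G'_v$. We can answer window queries to these remainders, and
\[
ST-R_vR'_v=G_vG'_v+R_vG'_v+G_vR'_v.
\]
We turn the right side into a graded sum. The first product is handled by Lemma~\ref{lem:thin}(3). For the second, consider a term $UV^\top/z$ of $G'_v$, of length $k$.

If $v=\infty$, we use (W1) to replace $R_\infty U$ by an $O(k)$-bit approximation. If $v=f$, we use (W2) to compute $U'=eR_fU\bmod ez$, so that
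\[
R_fUV^\top/z\equiv U'V^\top/(ez)\pmod1.
\]
In both cases we get a term of the same width and of length $O(k)$. The third product is symmetric.

The new $G_f$ differs from $ST$ by $R_fR'_f$ plus an integer matrix, so $ee'$ clears its denominator. The new $G_\infty$ differs from $ST$ by $R_\infty R'_\infty$ plus a rounding error, which we keep below $2^{-6\beta}$. Thus the result is coarse, and it is fine if the inputs are.
\end{proof}

\subsection{Compression}

Multiplication increases the size of a skeleton. The next lemma brings the size back to a bound that depends only on the height, as a gcd does for a fraction.

\begin{lemma}[From windows to skeletons]\label{lem:compress}
Suppose $h(T)\le H$. With $\Ot(1)$ window queries to $T$ and $\Ot(\cU)$ further time, we can compute a coarse skeleton of $T$ with high probability. It has the following properties.
\begin{enumerate}
\item It is fine if $\rank T\le\rho$.
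\item Each of $G_\infty,G_f$ has at most one term for each $r=1,2,4,\dots,\rho$, of width $O(r+\log H)$ and length $O(H/r)$.
\item The integer $e$ and the denominators of $G_f$ divide $\den(T)$.
\end{enumerate}
The construction of $G_\infty$ needs only $h_\infty(T)\le H$.
\end{lemma}
\begin{proof}
Both sums start at zero and are built in stages $r=1,2,4,\dots,\rho$. In stage $r$, let $k=H/r$ and $t=C(r+\log H)$ for a large constant $C$. Let $R$ be $T$ minus the current sum. By Lemma~\ref{lem:split}, a window query to $R$ costs one query to $T$ and $\Ot(\cU)$ time.

\paragraph{The sum $G_f$.} We maintain that $R\equiv\Pi T\pmod1$ for an integer matrix $\Pi$, and that $\den(R)\le2^{2k}$ at the start of the stage. This holds initially by \eqref{eq:decay}.

We first find $e=\den(R)$. Apply $R$ to $C\log H$ random $0/1$ vectors, modulo $1$ and to error $2^{-5k}$. Recover the fractions and take the least common multiple of their denominators. For each of the at most $2H$ primes $\pi\mid e$, the matrix $eR$ is nonzero modulo $\pi$, so it annihilates a random $0/1$ vector modulo $\pi$ with probability at most $1/2$. Hence the result is $e$ with high probability. If $e=1$ we stop.

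Next, choose $\Omega$ uniformly from $\{0,\dots,e-1\}^{n\times t}$ and compute $Y=eR\Omega\bmod e$ by (W2). We find matrices $P$ and $P'^\top$, with at most $t$ columns each, such that
\[
PP'Y\equiv Y\pmod e.
\]
If $Y$ has at most $t$ rows, take identity matrices. If it has at most $2t$ rows, Fact~\ref{fact:tri} gives an invertible $Q$ such that $QY$ vanishes below row $t$. Let $P'$ be the first $t$ rows of $Q$, and $P$ the first $t$ columns of $Q^{-1}$. Otherwise, recursively obtain $(P_i,P'_i)$ for the upper and lower halves $Y_1,Y_2$. Then obtain $(P_3,P'_3)$ for the stack of $P'_1Y_1$ and $P'_2Y_2$, and set
\[
P=\diag(P_1,P_2)P_3,\qquad P'=P'_3\diag(P'_1,P'_2).
\]
All of this is done modulo $e$, in time $\Ot(nt^{\omega-1}k)=\Ot(\cU)$.

Use (W2) to compute $X=eP'R\bmod e$, and add the term $PX/e$ to $G_f$. The new remainder is congruent to $(I-PP')R$ modulo $1$, which preserves the first invariant.

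To bound its denominator, let $e'=e_{r+1}(R)$. The group $\cG'=e'\cG(R)$ is generated by $r$ elements, and the columns of $e'R\Omega$ are $t$ independent uniform elements of it. They generate $\cG'$ unless, for some prime $\pi$, they fail to span the vector space $\cG'/\pi\cG'$, whose dimension is at most $r$. This has probability at most $\sum_\pi\pi^{r-t}$, which is negligible. Since $I-PP'$ annihilates these columns modulo $1$, it annihilates all of $\cG'$. Thus the new denominator divides $e'$. By Lemma~\ref{lem:height}(1) and \eqref{eq:decay},
\[
e'\le e_{r+1}(T)\le2^k,
\]
which is the second invariant for the next stage.

After the last stage we compute $e=\den(R)$ once more. It is at most $2^\beta$, and it equals $1$ if $\rank T\le\rho$. Property 3 follows from the first invariant.

\paragraph{The sum $G_\infty$.} Let $\delta=2^{-(c+3)\beta}$, for an integer constant $c$ chosen below. We maintain that after $j$ stages, the last of them being stage $r$,
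\begin{equation}\label{eq:inv}
\norm{R-\Pi T}\le j\delta\ \text{ for some }\norm\Pi\le1,\qquad \norm R\le2^{c\beta}(\sigma_{r+1}(T)+\delta).
\end{equation}
By \eqref{eq:decay}, every stage, including the first, then starts with $\norm R\le2^{O(k)}$.

Draw a random sign matrix $\Omega$ of size $n\times t$, and use (W1) to find $Y$ with $\norm{Y-R\Omega}\le\delta$. Define
\[
\Pi'=\delta^2(\delta^2I+YY^\top)^{-1}=I-Y(\delta^2I+Y^\top Y)^{-1}Y^\top.
\]
Then $\norm{\Pi'}\le1$ and $\norm{\Pi'Y}\le\delta$. We compute an $O(k)$-bit approximation $X$ to $(\delta^2I+Y^\top Y)^{-1}Y^\top R$, accurate enough that
\[
\norm{YX-(I-\Pi')R}\le\delta.
\]
All factors have norm $2^{O(k)}$. So this takes one query (W1) for $R^\top Y$, and $\Ot(\cU)$ time by Fact~\ref{fact:inv} and Lemma~\ref{lem:thin}. We add $YX$ to $G_\infty$, as a term whose denominator is a power of two. The new remainder is within $\delta$ of $\Pi'R$, which gives the first half of \eqref{eq:inv}.

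Let $V$ hold the top $r$ right singular vectors of $R$, and let $\Xi=(V^\top\Omega)^\dagger V^\top$. By Fact~\ref{fact:sign}, with high probability $\norm\Xi\le1$ and $V^\top(I-\Omega\Xi)=0$. Therefore
\[
R=R\Omega\Xi+R(I-VV^\top)(I-\Omega\Xi),
\]
and so
\[
\norm{\Pi'R}\le2\delta+(1+\sqrt{nt})\,\sigma_{r+1}(R)\le2\delta+(1+\sqrt{nt})(\sigma_{r+1}(T)+j\delta).
\]
Since $n,t,j\le2^{O(\beta)}$, the second half of \eqref{eq:inv} holds for a constant $c$ that does not depend on $\delta$. After the last stage, $\norm R\le2^{O(\beta)}$. If $\rank T\le\rho$, then $\norm R\le2^{c\beta}\delta=2^{-3\beta}$.
\end{proof}

\section{Exact Linear Systems}\label{sec:systems}

\subsection{Block Elimination on Skeletons}

Let $M\in\Q^{n\times n}$ be symmetric positive definite. For a dyadic interval $J\subseteq[n]$, let $L$ be the set of indices before $J$, and define the Schur complement
\[
S_J=M_{JJ}-M_{JL}M_{LL}^{-1}M_{LJ}.
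\]
Thus $S_{[n]}=M$. The following standard recursion computes $S_J^{-1}$ from $S_J$.

\begin{center}\fbox{\begin{minipage}{0.92\textwidth}
\textbf{Algorithm 1:} \textsc{Invert}$(S_J)$
\begin{enumerate}
\item If $|J|=1$, return $1/S_J$.
\item Let $J_1,J_2$ be the halves of $J$, and write $S_J=\begin{bmatrix}S_{J_1}&C\\C^\top&D\end{bmatrix}$.
\item Set $X_1=\textsc{Invert}(S_{J_1})$, $Y=X_1C$ and $S_{J_2}=D-C^\top Y$.
\item Set $X_2=\textsc{Invert}(S_{J_2})$ and $Z=YX_2$.
\item Return $\begin{bmatrix}X_1+ZY^\top&-Z\\-Z^\top&X_2\end{bmatrix}$.
\end{enumerate}
\end{minipage}}\end{center}

\begin{lemma}\label{lem:formula}
Every matrix formed by Algorithm 1 can be obtained from $M$ and the inverses of its leading principal submatrices by a bounded number of sums, differences, products, transpositions and restrictions to submatrices. In particular, its height is at most $c_0h(M)$ for an absolute constant $c_0$.
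\end{lemma}
\begin{proof}
The claim holds for $S_J$ by definition. It holds for $S_J^{-1}$ because this is the $J\times J$ block of $(M_{L\cup J,L\cup J})^{-1}$. Every other matrix is a bounded expression in these. The height bound follows from Lemma~\ref{lem:height}.
\end{proof}

\begin{lemma}[Dense inversion]\label{lem:dense}
Let $H$ be a power of two with $H\ge c_0h(M)$ and $H/n\ge\log H\ge2$. Then $\det M$ and a fine skeleton of $M^{-1}$, for $\rho=n$, can be computed with $\Ot(1)$ window queries to $M$ and $\Ot(n^{\omega-1}H)$ further time.
\end{lemma}
\begin{proof}
We run Algorithm 1. We store each $m\times m$ matrix that it forms as the output of Lemma~\ref{lem:compress}, with dimension $m$, $\rho=m$ and the same $H$. These skeletons are fine, so a window query to a stored matrix costs $\Ot(m^{\omega-1}H)$ by Lemma~\ref{lem:window}.

To store a new matrix, we must answer window queries to it. For sums, blocks and block matrices, these reduce to queries to stored matrices. Passing between dimensions $m$ and $m/2$ changes $\beta$ by a factor of two, which we absorb by doubling the length of the query. For a product, we apply Lemma~\ref{lem:mult} and then Lemma~\ref{lem:window}. At a leaf we find the number $S_J$ by (W3), and its reciprocal is a single term.

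Hence a call with $|J|=m$ costs $\Ot(m^{\omega-1}H)$ apart from its recursive calls. There are $n/m$ such calls, and the sum over $m$ is $\Ot(n^{\omega-1}H)$. There are $O(n)$ compressions, so all succeed with high probability.

Finally, $\det M=\prod_iS_{\{i\}}$. The partial products are leading principal minors. Their absolute values and denominators are at most $2^H$, so this product takes time $\Ot(nH)$.
\end{proof}

For $H=\Theta(n(\ell+\log n))$ and $\rho=n$, an integer matrix $A$ with $\ell$-bit entries is the single term $AI^\top$. If $A$ is nonsingular, the identity $A^{-1}=(A^\top A)^{-1}A^\top$ gives a fine skeleton of $A^{-1}$ in time $\Ot(n^\omega\ell)$. We also get $|\det A|$, and the sign is found modulo a random prime. This matches the bounds of \cite{Sto05}. What we need below is that the recursion works for \emph{rational} matrices, at a cost linear in the height.

\subsection{Sparse Matrices}

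The cost of Lemma~\ref{lem:dense} is concentrated in the top levels of the recursion. For sparse matrices we use coarse skeletons on those levels.

\begin{proof}[Proof of Theorem~\ref{thm:sparse}]
Let $\mu=\nnz(A)\ge n$. If $\mu\ge n^{\omega-1}$, the claimed bound is at least $n^\omega\ell$, and it follows from the dense algorithm and (W3). So assume $\mu<n^{\omega-1}$.

Let $M=A^\top A$. We do not form $M$. Any of its submatrices can be applied to a vector with $O(\mu)$ operations. Choose $H=\Theta(n(\ell+\log n))$ as in Lemma~\ref{lem:dense}. Define
\[
\tau=n\mu^\theta,\qquad t=\lceil\mu^{1/(\omega-1)}\rceil,
\]
and let $s$ be the least power of two with $s^{\omega-1}\ge\tau$. Since $\mu\le\tau\le n^{\omega-1}$, we have $t\le s\le n$.

Choose a random prime $p\in[H^c,2H^c]$ for a large constant $c$. The leading principal minors of $M$ have at most $nH$ prime factors in total, so with high probability $p$ divides none of them. By Lemma~\ref{lem:formula}, $p$ then divides the denominator of no matrix formed by Algorithm 1.

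\paragraph{Modular queries.} We claim that for $\rho=s$, a modular query to any of these matrices takes time $\Ot(\tau H)$. By Lemma~\ref{lem:formula}, it reduces to a bounded number of products with submatrices of $M$ and solves with leading principal submatrices $M'$. Each involves $\Ot(s)$ columns and a modulus $q$ with $\log q=O(H/s)$. The products cost $\Ot(\mu H)$.

To solve $M'X=B$ modulo $p^{2j}$, solve $M'X_0=B$ modulo $p^j$. Then solve $M'X_1=(B-M'X_0)/p^j$ modulo $p^j$, and return $X_0+p^jX_1$. The residual is computed with $A$ reduced modulo $p^{2j}$. Over this whole recursion the residuals cost $\Ot(\mu s\log q)=\Ot(\mu H)$. There are $O(H/s)$ base cases, and each is a solve modulo $p$ with $\Ot(s)$ columns.

As $s\ge t$, each base case needs $\Ot(s/t)$ applications of Fact~\ref{fact:krylov}, and each application costs $\Ot(n\mu)$. The total is
\[
\Ot\Bigl(\frac Hs\cdot\frac st\cdot n\mu\Bigr)=\Ot(\tau H),
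\]
which proves the claim.

\paragraph{The recursion.} We proceed as in Lemma~\ref{lem:dense}, except that an $m\times m$ matrix is compressed with
\[
\rho=\min\{m,s\}.
\]
Window queries to the input $M$ are answered by multiplying by $A$ and $A^\top$, in time $\Ot(\mu H)$. For $m\le s$ the skeletons are fine, and nothing changes.

For $m>s$ the skeletons are coarse. By Lemma~\ref{lem:compress}(3) and Lemma~\ref{lem:mult}, $p$ divides no denominator of any $G_f$, either in a stored skeleton or in the product of two. So Lemma~\ref{lem:window} answers a window query to a stored matrix or to such a product in time $\Ot(ms^{\omega-2}H+\tau H)$. Here we use that the products are themselves formed by Algorithm 1, so the claim covers their modular queries. Modular queries go directly to $A$ and do not involve any other stored matrix.

A call with $|J|=m>s$ makes $\Ot(1)$ window queries. Apart from its recursive calls, it therefore costs $\Ot(ms^{\omega-2}H+\tau H)$. Summing over powers of two $m$, the total time is
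\[
\Ot\Bigl(\sum_{m\le s}\frac nm\,m^{\omega-1}H+\sum_{m>s}\frac nm\,(ms^{\omega-2}H+\tau H)\Bigr)=\Ot\Bigl(nH\Bigl(s^{\omega-2}+\frac\tau s\Bigr)\Bigr).
\]
By the choice of $s$, this is
\begin{equation}\label{eq:total}
\Ot(nH\tau^\theta)=\Ot(n^{2+\theta}\mu^{\theta^2}\ell).
\end{equation}

\paragraph{The output.} One query (W3) to the stored $M^{-1}$ gives $M^{-1}(A^\top b)=A^{-1}b$. The leaves give $\det M=(\det A)^2$. The sign of $\det A$ is determined by its nonzero residue modulo $p$, which Wiedemann's algorithm \cite{Wie86} computes with high probability in time $\Ot(n\mu)$.
\end{proof}

\section{Exact Inverse Maintenance}\label{sec:dynamic}

The difference of two inverses has height $\Ot(n\ell)$, however many updates separate them. We use this to merge the Sherman--Morrison corrections.

\begin{proof}[Proof of Theorem~\ref{thm:dynamic}]
We reinitialize after every $n$ updates, at an amortized cost of $\Ot(n^{\omega-1}\ell)$. Let $A_i$ be the matrix after $i<n$ updates. Choose $H=\Theta(n(\ell+\log n))$ large enough to bound the height of every $A_i^{-1}-A_j^{-1}$, which is possible by Lemma~\ref{lem:height}.

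\textsc{Initialize} computes $\det A_0$ and a fine skeleton of $A_0^{-1}$ with $\rho=n$. After $i$ updates, the binary expansion of $i$ partitions $(0,i]$ into at most $\log n$ intervals $(a,a+2^j]$. For each of them we keep a fine skeleton, with $\rho=2^j$, of
\[
A_{a+2^j}^{-1}-A_a^{-1}.
\]
This matrix has rank at most $2^j$.

\paragraph{Query.} Let $G_\infty$ and $G_f$ be the sums of the corresponding parts of all stored skeletons. Then $A_i^{-1}-G_f$ is integral, and $\norm{A_i^{-1}-G_\infty}\le(1+\log n)2^{-3H/n}$. Since $\norm b\le\sqrt n\,2^\ell$,
\[
A_i^{-1}b=G_fb+\round(G_\infty b-G_fb).
\]
A term of width $r$ and length $k$ is applied to $b$ exactly in time $\Ot(nrk)=\Ot(nH)$. There are $\Ot(1)$ terms, and the product of their denominators has $\Ot(H)$ bits. So the query takes time $\Ot(nH)$. The transposed query is the same.

\paragraph{Update.} Compute $x=A_i^{-1}u$ and $y=A_i^{-\top}v$ by two queries. Then
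\[
\det A_{i+1}=(1+v^\top x)\det A_i,\qquad A_{i+1}^{-1}-A_i^{-1}=-\frac{(x\det A_i)(y\det A_i)^\top}{\det A_i\cdot\det A_{i+1}}.
\]
The difference is a term of width one and length $O(H)$, so it is its own fine skeleton.

While two stored intervals have the same length $2^j$, we merge them. Lemma~\ref{lem:window} answers window queries to the sum of their matrices. That sum has height at most $H$ and rank at most $\rho=2^{j+1}$. Hence Lemma~\ref{lem:compress} gives a fine skeleton in time $\Ot(n\rho^{\omega-2}H)$. Such a merge happens once every $\rho$ updates. As $\omega\le3$, the amortized cost over all $j$ is $\Ot(nH)$.

Each compression uses fresh random bits and succeeds with high probability on every input. Thus the analysis also covers adaptively chosen operations.
\end{proof}

\section{Weighted Regression and Linear Programming}\label{sec:weighted}

\subsection{Weighted Linear Regression}

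The height of $A^\top WA$ can be of order $n\ell_W$, which is too large for Lemma~\ref{lem:dense}. We show that the column space of $W^{1/2}A$ is nevertheless close to that of a matrix whose height does not depend on the weights. In this section we always take $\rho$ equal to the dimension.

\begin{proof}[Proof of Theorem~\ref{thm:weighted}]
Let $H=\Theta(n(\ell+\log(n/\epsilon)))$ with a large constant, and let $\eta=2^{-H/n}$. Choose a diagonal $D$ with $|D_i-\sqrt{W_i}|\le\eta\sqrt{W_i}$, such that each $1/D_i$ is a floating-point number with an $O(H/n)$-bit significand. Sort the rows so that $D_1\ge\dots\ge D_n$.

Let $\cB$ be the set of rows of $A$ that are not in the span of the earlier rows. It can be found modulo a random prime in time $\Ot(n^\omega+n^2\ell)$ \cite{IMH82}, and the result is correct unless the prime divides $\det A_\cB$. Define
\[
C=AA_\cB^{-1},\qquad Y=DCD_\cB^{-1},\qquad\text{so that}\quad DA=YD_\cB A_\cB.
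\]
We index the columns of $C$ and $Y$ by $\cB$ and insert zero columns elsewhere. Then $C$ is lower triangular and $Y=DCD^{-1}$. Lemmas~\ref{lem:dense} and~\ref{lem:mult} give a fine skeleton of $C$.

\paragraph{Bounding $h_\infty(Y)$.} A nonzero minor of $C$ has a matching of its rows $i$ to its columns $j$ with $i\ge j$. The corresponding minor of $Y$ is multiplied by the product of the ratios $D_i/D_j\le1$. By Cauchy--Binet, $\det(I+Y^\top Y)$ is the sum of the squares of all minors of $Y$, including the empty one. Hence it is at most $\det(I+C^\top C)$. Since $1+\sigma^2\le(1+\sigma)^2\le2(1+\sigma^2)$,
\[
h_\infty(Y)\le h_\infty(C)+n/2\le H/2.
\]

\paragraph{Approximating $Y$.} For each dyadic interval $J$, of size $m$ and with halves $J_1,J_2$, we compute fine skeletons of $C_{JJ}$ and $C_{J_2J_1}$. We do this from the top down, by Lemmas~\ref{lem:window} and~\ref{lem:compress}. We then compute, from the bottom up, a graded sum within $\eta\log m$ of $Y_{JJ}$. For $m=1$ the entry is $1$ or $0$, according to membership in $\cB$.

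For $m>1$, the two diagonal blocks are given by recursion. Let $\lambda$ be the last entry of $D_{J_1}$. The remaining nonzero block is
\[
Y_{J_2J_1}=(D_{J_2}/\lambda)\,C_{J_2J_1}\,(\lambda D_{J_1}^{-1}).
\]
Both diagonal factors have entries in $(0,1]$. So replacing $C_{J_2J_1}$ by its sum $G_\infty$ causes an error of at most $\eta^3$. For each term of length $k$, we round the diagonal factors to $O(k)$ fractional bits and absorb them into the factors of the term. This adds a total error of at most $\eta^3$.

The three blocks form a graded sum within distance $1$ of $Y_{JJ}$. Its value of $h_\infty$ is therefore at most $H/2+m\le H$. We replace it by the sum $G_\infty$ of Lemma~\ref{lem:compress}, which has fixed size and adds another error of $\eta^3$. The error of a block diagonal matrix is the larger of the two block errors, so the error grows by at most $3\eta^3\le\eta$ per level.

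An interval of size $m$ costs $\Ot(m^{\omega-1}H)$. In total time $\Ot(n^{\omega-1}H)$, we obtain a graded sum $\tilde Y$ with $\norm{\tilde Y-Y}\le\eta\log n$.

\paragraph{Solving the system.} Keep only the columns of $\tilde Y$ in $\cB$, and let $\tilde A=\tilde YD_\cB A_\cB$. We have $\norm{D_\cB A_\cB z}\le\norm{DAz}$ for all $z$, and hence
\[
\norm{(\tilde A-W^{1/2}A)z}\le\eta(1+2\log n)\norm{W^{1/2}Az}\le\frac\epsilon{10}\norm{W^{1/2}Az}.
\]
So $\tilde A$ has full column rank, and the largest principal angle between the two column spaces has sine at most $\epsilon/10$. This gives $\norm{\pi_{\tilde Y}-\pi_{W^{1/2}A}}\le\epsilon/10$. Also, $\tilde A^\top\tilde A$ lies between $(1-\epsilon/10)^2A^\top WA$ and $(1+\epsilon/10)^2A^\top WA$. Therefore
\[
\hat x=(\tilde A^\top\tilde A)^{-1}g=A_\cB^{-1}D_\cB^{-1}(\tilde Y^\top\tilde Y)^{-1}D_\cB^{-1}A_\cB^{-\top}g
\]
has the required accuracy.

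It remains to compute $\pi_{\tilde Y}$ and $\hat x$. As a graded sum, $\tilde Y$ has height $\Ot(H)$ and is its own fine skeleton. With a larger parameter $H'=\Ot(H)$, Lemmas~\ref{lem:mult} and~\ref{lem:dense} give fine skeletons of $(\tilde Y^\top\tilde Y)^{-1}$ and of $\pi_{\tilde Y}=\tilde Y(\tilde Y^\top\tilde Y)^{-1}\tilde Y^\top$. The projection has norm one, so (W1) with $B=I$ yields $\tilde P$.

We evaluate $\hat x$ exactly, from right to left. Each intermediate vector has numerators and a common denominator of $O(H'+\ell_W+\ell_g)$ bits. To apply one of the three nondiagonal factors, we cut the numerators into $H'$-bit pieces and use (W3) on each piece. This takes time $\Ot(n^{\omega-1}(H'+\ell_W+\ell_g))$, which is the claimed bound.
\end{proof}

\subsection{Linear Programming}

We use the following form of \cite[Theorem~1.2]{GPV23}. Suppose an LP has $O(n)$ variables, a constraint matrix of full rank, and $O(\Lambda)$-bit fixed-point data. Suppose also that its condition number, the ratio of its radii, and $1/\delta$ are all $2^{O(\Lambda)}$. Then their robust interior point method returns a nonnegative point, with constraint residual and objective error at most $\delta$, in time $\Ot((n^\omega+n^{2.5-\alpha/2}+n^{2+1/6})\Lambda^2)$.

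\begin{proof}[Proof of Corollary~\ref{cor:lp}]
We may assume that $r,R,\epsilon$ are powers of two and $c\ne0$. After scaling, $R=1$ and $1/2\le\norm c\le1$. Let $P=\pi_A$ and $x_0=A(A^\top A)^{-1}b$, so that the equality constraints read $Px=x_0$. By Lemma~\ref{lem:dense} and (W3), we can compute $x_0$, and apply $P$ to an $O(\Lambda)$-bit vector, exactly in time $\Ot(n^\omega(\ell+\Lambda))$.

Let $\eta=\epsilon r/32$, and let $\delta$ be the largest power of two below $\eta/(10n)$. Compute $O(\Lambda)$-bit approximations $\tilde P,\tilde x_0,\tilde c$ with error $\delta/8$, using Theorem~\ref{thm:weighted} for $\tilde P$. Consider minimizing $\tilde c^\top x$ subject to
\[
\tilde Px+\delta(y-y')=\tilde x_0,\qquad\one^\top(x+y+y')+z=5n,\qquad x\ge\eta\one,\quad y,y',z\ge0.
\]
This is in standard form in the variables $x-\eta\one,y,y',z$. The coefficients of $(y,z)$ form a triangular matrix whose inverse has norm $O(n/\delta)$. So the constraint matrix has full rank and condition number $2^{O(\Lambda)}$. The outer radius is at most $5n$.

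Every feasible point of the original LP with $x\ge\eta\one$ extends to the new one. Indeed, take $y'=\one$ and $y=\one+(\tilde x_0-\tilde Px)/\delta$. The entries of $y$ lie in $[3/4,5/4]$, and so $z\ge n$. Extending the point that defines $r$ shows that the new inner radius is at least $r/2$. Mixing that point, with weight $\epsilon/32$, into an optimal solution shows that the new optimum exceeds the old one by at most $\epsilon/16+\delta$.

Solve the new LP to accuracy $\delta$. The entries of the returned point sum to at most $6n$, so $\norm{Px-x_0}\le10n\delta\le\eta$. Output
\[
\hat x=x-(Px-x_0).
\]
Then $A^\top\hat x=b$ exactly, and $\hat x\ge0$ because $x\ge\eta\one$. Its objective value exceeds the optimum by at most $\epsilon/16+(n+2)\delta+\eta\le\epsilon/2\le\epsilon\norm c$.
\end{proof}

\section{Open Problems}

\paragraph{Nearly quadratic exact solvers.} Can a system with $\Ot(n)$ short entries be solved exactly in time $n^{2+o(1)}$? By \eqref{eq:total}, our algorithm costs $\Ot(n^2\tau^\theta\ell)$, where $\tau$ is the amortized cost of a solve modulo $p$. Even $\tau=\Ot(n)$ would give only $n^{2+\theta}$, so a further idea is needed.

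\paragraph{Deterministic sparse solvers.} Kelner's approximate solver is deterministic. Is there a deterministic exact solver that beats $n^\omega$ on sparse inputs?

\paragraph{Sparse and tall weighted regression.} Theorem~\ref{thm:weighted} uses neither the sparsity of $A$ nor a gap between $n$ and $d$. It would be useful to exploit both while keeping the running time independent of the condition number.

\end{document}
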